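\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\cE{\mathcal{E}}
\def\F{\mathcal{F}}
\def\C{\mathcal{C}}
\def\h{\mathsf{h}}
\def\Osc{\operatorname{Osc}}
\def\dist{\operatorname{dist}}
\def\HK{\mathrm{HK}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\newtheorem{Example}{Example}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]

\begin{document}

\title{Sub-Gaussian heat kernel estimates and fractal scaling limits from perpetual homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
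We study Brownian motion in a potential $V=\sum_k U_k(x/R_k)$ on $\R^d$, $d\geq2$, made of infinitely many periodic scales with bounded ratios. Let $D_n$ be the effective diffusivity of the scales up to $R_n$. We show that two-sided sub-Gaussian heat kernel estimates force the condition numbers of the $D_n$ to be bounded. We prove the converse for all planar media, for all media with even potentials, and for all media whose ratios are large enough. The time needed to travel a distance $R_n$ is then comparable to $R_n^2/\|D_n\|$ from every starting point. In the self-similar case we prove that the rescaled motion converges to a self-similar diffusion. Unless the potential is a coboundary, the limit has a singular reversible measure and walk dimension greater than two. Convergence holds at every amplitude and every ratio for potentials with the symmetries of the cube, and at large ratios for an open set of potentials, with no symmetry assumption.
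\end{abstract}

\tableofcontents

\section{Introduction}

A diffusion that meets new obstacles at every scale is expected to behave like a diffusion on a fractal. Ben Arous and Owhadi \cite{BO} introduced a model in which this can be tested:
\begin{equation}\label{sde}
dy_t=d\omega_t-\nabla V(y_t)\,dt,\qquad V(x)=\sum_{k\geq0}U_k(x/R_k),
\end{equation}
where the $U_k$ are periodic and the ratios $R_{k+1}/R_k$ are bounded. The process homogenizes one scale after another and never finishes. Their aim was to derive from this mechanism alone the anomalous behavior that Barlow and Bass \cite{BB} had obtained on Sierpinski carpets from self-similarity and reflections.

They proved that, for large enough ratios, the effective diffusivity $D_n$ of the scales up to $R_n$ decays exponentially. They deduced that exit times are anomalously long on average over the starting point. Dimension one is treated in \cite{O}. For $d\geq2$, their pointwise estimates and their upper bound on the tail of the heat kernel depend on an unproved stability property \cite[Condition 3.1]{BO}, and they carry errors in the exponents. They obtained no lower bound on the heat kernel, no Harnack inequality and no scaling limit.

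We show here that the heat kernel estimates known on carpets are governed by one property of the medium: the anisotropy of $D_n$ must stay bounded. This is always necessary. We prove that it is sufficient in the plane, with no symmetry, no self-similarity and no restriction on the amplitude or the ratios. We prove the same in every dimension when the potentials are even, and also, without symmetry, when the ratios are large. The estimates are pointwise and sharp up to constants, and they imply the stability condition of \cite{BO}. We then construct the scaling limit of the self-similar model.

The closest earlier work is the following. On carpets, heat kernel estimates, uniqueness and convergence are proved in \cite{BB,BBKT,CC}. Cao, Qiu and Wang \cite{CQW} treat a planar carpet with self-similar weights that have all the symmetries of the square. Armstrong, Bou-Rabee and Kuusi \cite{ABK} recently constructed the scaling limit for a random analogue of \eqref{sde}, at weak disorder and for a law with the symmetries of the cube. Harnack inequalities under a hypothesis of coarse-grained ellipticity are proved in \cite{AADKM}. Our results in the plane and for even potentials need no small parameter.

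The proofs use the harmonic coordinates of the periodic approximations as cutoff functions. In the plane we bound these coordinates by comparing two consecutive scales along a periodic grid of curves. For even potentials we prove the Poincar\'e inequality by moving mass along straight rows of cells, one digit of the position at a time. Several tools are borrowed. We use the stability theory of heat kernel bounds \cite{GHL}, planar duality and oscillating test functions \cite{JKO}, and Eriksson-Bique's Whitney blending \cite{EB}. Folding and the subtraction of Dirichlet forms come from \cite{BBKT}. For large ratios we alternate between homogenizing and adding a scale, as is done in \cite{ABK}.

Section 2 describes the medium, Section 3 states the results and Section 4 proves them.

\section{The multi-scale medium}

Let $d\geq2$ and $\T^d=\R^d/\Z^d$. We make the following assumptions.
\begin{enumerate}
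\item \underline{The potentials.} For some $\alpha\in(0,1]$ and $K<\infty$, the functions $U_k:\T^d\to\R$ satisfy
\begin{equation}\label{hypU}
U_k(0)=0,\qquad |U_k(x)-U_k(y)|\leq K|x-y|^\alpha .
\end{equation}
\item \underline{The scales.} $R_0=1$, the ratios $R_{k+1}/R_k$ are integers, and
\begin{equation}\label{hypR}
2\leq\rho_{\min}\leq R_{k+1}/R_k\leq\rho_{\max}<\infty .
\end{equation}
\end{enumerate}
For $k<0$ we set $U_k=0$ and $R_k=\rho_{\min}^k$. Put
\[
V_n=\sum_{k\leq n}U_k(\cdot/R_k),\qquad W_n=\sum_{k>n}U_k(\cdot/R_k),\qquad \mu=e^{-2V}dx .
\]
The process $y_t$ is the diffusion with Dirichlet form $\frac12\int|\nabla f|^2d\mu$ on $L^2(\mu)$. Its transition density with respect to $\mu$ is $p_t(x,y)$, and $\tau(x,r)$ is its exit time from $B(x,r)$.

For $U\in C(\T^d)$ and a positive definite matrix $A$, define the symmetric matrix $H_U(A)$ by
\begin{equation}\label{HU}
l\cdot H_U(A)l=\min_F\int_{\T^d}\nabla F\cdot A\nabla F\,e^{-2U}dx\Big/\int_{\T^d}e^{-2U}dx ,
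\end{equation}
where $F(x)-l\cdot x$ is periodic. The effective diffusivity of $V_n$ is $D_n=H_{V_n(R_n\cdot)}(I)$. We write
\begin{equation}\label{Psi}
a_n=\lambda_{\max}(D_n),\qquad n(r)=\max\{n:R_n\leq r\},\qquad \Psi(r)=\int_0^r\frac{2s\,ds}{a_{n(s)}} .
\end{equation}
We will see that $\Psi(r)\asymp r^2/a_{n(r)}$, where $\asymp$ means that the ratio lies between two positive constants. The medium has \emph{bounded anisotropy} if, for some $\kappa<\infty$,
\begin{equation}\label{iso}
\lambda_{\max}(D_n)\leq\kappa\,\lambda_{\min}(D_n)\qquad\text{for all }n .
\end{equation}

A \emph{scale function} is an increasing homeomorphism $\tilde\Psi$ of $[0,\infty)$ such that $c(R/r)^{\beta_1}\leq\tilde\Psi(R)/\tilde\Psi(r)\leq C(R/r)^{\beta_2}$ for $r\leq R$, with $1<\beta_1\leq\beta_2$. We say that $\HK(\tilde\Psi)$ holds if, for all $t>0$ and all $x,y$,
\begin{equation}\label{HK}
\frac{c\,e^{-C\Phi(|x-y|,t)}}{\mu\big(B(x,\tilde\Psi^{-1}(t))\big)}\leq p_t(x,y)\leq\frac{C\,e^{-c\Phi(|x-y|,t)}}{\mu\big(B(x,\tilde\Psi^{-1}(t))\big)},
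\end{equation}
where $\Phi(R,t)=\sup_{s>0}\big(R/s-t/\tilde\Psi(s)\big)$. For $\tilde\Psi(r)=r^{d_w}$ one has $\Phi(R,t)\asymp(R^{d_w}/t)^{1/(d_w-1)}$, the form familiar from fractals.

\section{Main results}

\subsection{Heat kernel estimates}

\begin{Theorem}\label{main}
\begin{enumerate}
\item If $\HK(\tilde\Psi)$ holds for some scale function $\tilde\Psi$, then \eqref{iso} holds for some $\kappa$, and $\tilde\Psi\asymp\Psi$.
\item Conversely, \eqref{iso} implies $\HK(\Psi)$ in each of the following cases:
\begin{enumerate}
\item[(a)] $d=2$;
\item[(b)] every $U_k$ is an even function of each coordinate;
\item[(c)] $\rho_{\min}\geq\rho_0$, where $\rho_0$ depends only on $d,\alpha,K,\kappa$.
\end{enumerate}
The constants depend only on $d,\alpha,K,\kappa$, and in case (b) also on $\rho_{\max}$.
\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{cor}
Assume \eqref{iso} and one of (a), (b), (c). Then the elliptic and parabolic Harnack inequalities hold at all scales, and
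\[
\E_x[\tau(x,r)]\asymp\frac{r^2}{\lambda_{\max}(D_{n(r)})}\qquad\text{for all }x\in\R^d,\ r>0 .
\]
Moreover, Condition 3.1 of \cite{BO} holds.
\end{Corollary}

Whenever $D_n$ decays exponentially, as in \cite[Corollary 3.2]{BO}, this gives $\E_x[\tau(x,r)]\geq cr^{2+\nu}$ for $r\geq1$, with $\nu>0$, at every point $x$.

\begin{Example}
If all the $U_k$ are invariant under one irreducible group of orthogonal integer matrices, then \eqref{iso} holds with $\kappa=1$. In the plane the quarter turn $x\mapsto x^\perp$ is enough.

If instead $d=2$ and $U_k(x^\perp)=-U_k(x)$, the duality \eqref{dual} gives $D_n=Z_n^{-1}I$, where $Z_n$ is the mean of $e^{-2V_n}$. The exit times are then explicit: $\E_x[\tau(x,R_n)]\asymp R_n^2Z_n$.
\end{Example}

\begin{Example}
Let $d=2$ and $U_k(x)=u_1(x_1)+u_2(x_2)$, where the two numbers $\int e^{2u_i}\int e^{-2u_i}$ are different. For large ratios, the eigenvalues of $D_n$ decay at different rates, by \cite[Theorem 3.1]{BO} in dimension one. So \eqref{HK} fails for every scale function.
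\end{Example}

\subsection{Bounded anisotropy without symmetry}

\begin{Definition}
A potential $U_*\in C^\alpha(\T^d)$ is \emph{stable} if there is a positive definite matrix $A_*$ with two properties. First, $H_{U_*}(A_*)$ is proportional to $A_*$. Second, the corresponding minimizers $F_l$ in \eqref{HU} satisfy $\partial_vF_l\not\equiv0$ for all nonzero $l,v\in\R^d$.
\end{Definition}

\begin{Theorem}\label{open}
Let $U_*$ be stable. There are $\delta>0$ and $\rho_1<\infty$, depending on $U_*,\alpha,K$, such that \eqref{iso} and $\HK(\Psi)$ hold whenever $\sup_{k\geq0}\|U_k-U_*\|_\infty\leq\delta$ and $\rho_{\min}\geq\rho_1$.
\end{Theorem}

\begin{Example}
Let $u=\sum_i\cos2\pi x_i+\sum_{i<j}\cos2\pi x_i\cos2\pi x_j$. For small $\epsilon\neq0$, the potential $\epsilon(u-u(0))$ is stable with $A_*=I$. The first property follows from symmetry. For the second, $\Delta\partial_vF_l=2\epsilon\,\partial_v\partial_lu+O(\epsilon^2)$ uniformly over unit vectors $v,l$. If $\partial_v\partial_lu\equiv0$, the Fourier coefficients of $u$ give $v\otimes l+l\otimes v=0$, which is impossible.
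\end{Example}

\subsection{The self-similar case}

Now let $U_k=U$ and $R_k=\rho^k$ for $k\geq0$. We call $U$ a \emph{coboundary} if $U(x)=g(\rho x)-g(x)$ with $g\in C(\T^d)$. Let $\nu$ be the weak limit of the probability measures $\nu_n$ on $\T^d$ proportional to $e^{-2V_n(\rho^nx)}dx$. We extend it periodically and put
\[
\mu^\infty=\exp\Big(-2\sum_{k\geq1}U(x/\rho^k)\Big)\,\nu .
\]

\begin{Theorem}\label{limit}
\begin{enumerate}
\item If $\HK(\Psi)$ holds, there is $\lambda\in(0,1]$ such that $a_n\asymp\lambda^n$ for $n\geq0$. Hence $\Psi(r)\asymp r^{d_w}$ for $r\geq1$, where
\[
d_w=2+\frac{\ln(1/\lambda)}{\ln\rho}.
\]
Unless $U$ is a coboundary, $d_w>2$ and $\mu^\infty$ is singular with respect to Lebesgue measure.
\item Assume one of the following:
\begin{enumerate}
\item[(A)] $U$ is invariant under signed permutations of the coordinates, and $\rho\geq2$ is arbitrary;
\item[(B)] $U_*$ is stable, $\|U-U_*\|_\infty\leq\delta$ and $\rho\geq\rho_1$, for suitable $\delta>0$ and $\rho_1$ depending on $U_*,\alpha,K$.
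\end{enumerate}
Then $\HK(\Psi)$ holds. For every $x\in\R^d$, the processes
\[
Y^n_t=\rho^{-n}y_{\rho^{2n}t/a_n},\qquad y_0=\rho^nx,
\]
converge in law in $C([0,\infty);\R^d)$ to a diffusion $Y$ started at $x$. This diffusion is symmetric with respect to $\mu^\infty$ and satisfies $\HK(r^{d_w})$ with that measure. It is invariant under the scaling $Y_t\mapsto\rho^{-1}Y_{\rho^{d_w}t}$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
We do not know whether \eqref{iso} implies $\HK(\Psi)$ when $d\geq3$, the ratios are small and there is no symmetry. We do not describe the heat kernel when \eqref{iso} fails. Conjecture 3.1 of \cite{BO} is neither used nor decided here.
\end{Remark}

\section{Proofs}

\subsection{Multi-scale forms}

\subsubsection{Heat kernel bounds and functional inequalities}

Let $(\cE,\F)$ be a strongly local regular Dirichlet form on $L^2(\R^d,\mu)$ \cite{FOT}. Its energy measure $\Gamma$ is normalized by $\cE(f)=\Gamma(f)(\R^d)$. For a ball $B$ of radius $r$, a \emph{cutoff} is a function $\eta\in\F\cap C_c(2B)$ with $0\leq\eta\leq1$ and $\eta=1$ on $B$. Given a scale function $\Psi$, we consider three conditions with constant $X$:
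\begin{align*}
&\text{PI:}&&\int_B|f-f_B|^2d\mu\leq X\Psi(r)\,\Gamma(f)(\Lambda B);\\
&\text{Cap:}&&\cE(\eta)\leq X\mu(B)/\Psi(r)\quad\text{for some cutoff }\eta;\\
&\text{CS:}&&\int f^2d\Gamma(\eta)\leq X\Gamma(f)(2B)+\frac{X}{\Psi(r)}\int_{2B}f^2d\mu\quad\text{for some cutoff }\eta .
\end{align*}
They are required for all balls and all $f$, and $\Lambda\geq2$ is fixed. It is enough to check them on continuous $f$. If $\mu$ is doubling, CS implies Cap. We use the following known result; see \cite[Theorem 1.2]{GHL}, together with \cite{GT,BGK}, and \cite{M} for this form of CS.

\begin{Theorem}\label{known}
Let $\mu$ be doubling. The following are equivalent:
\begin{enumerate}
\item[(i)] $\HK(\Psi)$;
\item[(ii)] PI and CS;
\item[(iii)] the elliptic Harnack inequality, together with $\operatorname{cap}(B,2B)\asymp\mu(B)/\Psi(r)$.
\end{enumerate}
They imply PI with $\Lambda=2$, the parabolic Harnack inequality, H\"older continuity of the heat kernel, and $\E_x[\tau(x,r)]\asymp\Psi(r)$. The constants in each conclusion depend only on those in the hypotheses.
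\end{Theorem}

\subsubsection{The setting}

We will apply our estimates to singular limit forms, so we work in a setting that contains them. Let $(U_k,R_k)_{k\in\Z}$ satisfy \eqref{hypU} and \eqref{hypR}, where $U_k$ no longer has to vanish for $k<0$. We call $(\cE,\F)$ a \emph{multi-scale form} if, for every $n\in\Z$, the pair
\[
\mu_n=e^{2W_n}\mu,\qquad\Gamma_n=e^{2W_n}\Gamma
\]
is invariant under translations by $R_n\Z^d$. We also require that, on each ball, the form be comparable to one that satisfies \eqref{HK}. This ensures that local Poincar\'e inequalities hold and that harmonic functions are continuous.

The model of Section 2 is the example $\Gamma(f)=|\nabla f|^2\mu$. Each pair $(\mu_n,\Gamma_n)$ is itself a multi-scale form, with $U_k=0$ for $k>n$.

An \emph{$n$-cube} is a set $Q=R_n(z+[0,1)^d)$ with $z\in\Z^d$. We write $f_Q$ for the $\mu_n$-average of $f$ on $Q$, and $Q^*$ for a concentric ball of radius $CR_n$. Put $Z_n=\mu_n(Q)/R_n^d$.

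Let $F^n_l=l\cdot F^n$ minimize $\Gamma_n(u)(Q)$ among functions $u$ such that $u-l\cdot x$ is $R_n\Z^d$-periodic. The components of $F^n$ are the \emph{harmonic coordinates}. They are harmonic for $\Gamma_n$ and unique up to additive constants. We define $D_n$ by
\[
\Gamma_n(F^n_i,F^n_j)(Q)=(D_n)_{ij}\,\mu_n(Q),
\]
and $a_n,\Psi$ by \eqref{Psi}. We abbreviate $\Gamma_n(F^n)=\sum_i\Gamma_n(F^n_i)$.

By \eqref{hypU},
\begin{equation}\label{W}
|W_n(x)-W_n(y)|\leq C\big(|x-y|/R_{n+1}\big)^\alpha,\qquad|W_{n+1}-W_n|\leq C .
\end{equation}
So on a ball of radius $CR_{n+1}$, the pair $(\mu,\Gamma)$ is comparable to a constant multiple of $(\mu_m,\Gamma_m)$ whenever $m\geq n-C$. We call this \emph{local comparison}. It has the following consequences.
\begin{itemize}
\item The measure $\mu$ is doubling.
\item A translation by $v\in R_n\Z^d$ with $|v|\leq CR_{n+1}$ changes $\mu$ and $\Gamma$ by bounded factors.
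\item $D_{n+1}\asymp D_n$. Using $F^n$ as a test function, $D_N\leq CD_n$ for all $N\geq n$.
\end{itemize}
Therefore
\begin{equation}\label{scale}
\Psi(r)\asymp r^2/a_{n(r)},\qquad c(R/r)^2\leq\Psi(R)/\Psi(r)\leq C(R/r)^C\quad(r\leq R).
\end{equation}
All these constants depend only on $d,\alpha,K$.

\subsubsection{Discrete energies: part 1 of Theorem \ref{main}}

Assume PI and Cap for a scale function $\tilde\Psi$. Write $Q\sim Q'$ if the closures of two $n$-cubes meet. For a family of numbers $u=(u_Q)$ put
\[
N_n(u)=\sum_{Q\sim Q'}\mu(Q)(u_Q-u_{Q'})^2,
\]
and write $N_n(f)$ when $u_Q=f_Q$.

Take a cutoff for a ball $Q^*$, and divide its translates under $R_n\Z^d$ by their sum. This gives a partition of unity $(\theta_Q)$ with $\cE(\theta_Q)\leq C\mu(Q)/\tilde\Psi(R_n)$. Summing over cubes, we get
\begin{equation}\label{disc}
N_n(f)\leq C\tilde\Psi(R_n)\cE(f),\qquad\cE\Big(\sum_Qu_Q\theta_Q\Big)\leq\frac{CN_n(u)}{\tilde\Psi(R_n)} .
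\end{equation}
As $n\to-\infty$, $\sum f_Q\theta_Q\to f$ in $L^2(\mu)$. Set $\cE=\infty$ outside $\F$. Lower semicontinuity then gives, for all $f\in L^2(\mu)$,
\begin{equation}\label{besov}
c\,\sup_n\frac{N_n(f)}{\tilde\Psi(R_n)}\leq\cE(f)\leq C\liminf_{n\to-\infty}\frac{N_n(f)}{\tilde\Psi(R_n)} .
\end{equation}

By local comparison, the cube-by-cube inequalities behind \eqref{disc} also hold for $(\mu_N,\Gamma_N)$ when $N\geq n$. We sum them over the $n$-cubes of one $N$-cube $Q_N$ and obtain
\begin{equation}\label{discD}
l\cdot D_Nl\asymp\frac1{\tilde\Psi(R_n)}\min_u\sum_{Q\subset Q_N}\ \sum_{Q'\sim Q}\frac{\mu_N(Q)}{\mu_N(Q_N)}(u_Q-u_{Q'})^2 ,
\end{equation}
where $u_{Q+z}=u_Q+l\cdot z$ for $z\in R_N\Z^d$. For $N=n$ this reads $l\cdot D_nl\asymp R_n^2|l|^2/\tilde\Psi(R_n)$. With Theorem \ref{known}, this proves part 1 of Theorem \ref{main}.

\subsubsection{Harmonic coordinates as cutoff functions}

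\begin{Lemma}\label{glue}
Let $\Omega$ be open, let $f\in\F_{loc}$ be continuous, and let $g$ be a continuous function equal to $f$ outside $\Omega$. Suppose that $g\in\F_{loc}(\Omega)$, with finite energy on bounded subsets of $\Omega$. Then $g\in\F_{loc}$, and $\Gamma(g)=\Gamma(f)$ outside $\Omega$.
\end{Lemma}

\begin{proof}
Put $u=g-f$ and $u_\epsilon=\operatorname{sign}(u)(|u|-\epsilon)_+$. The support of $u_\epsilon$ lies in $\Omega$, so $u_\epsilon\in\F_{loc}$. For $\epsilon'<\epsilon$ we have $\Gamma(u_\epsilon-u_{\epsilon'})\leq1_{\{0<|u|\leq\epsilon\}}\Gamma(u)$. So $u_\epsilon$ converges to $u$ locally in energy, and $\Gamma(u)$ is carried by $\Omega$.
\end{proof}

The next lemma is a version of the Whitney blending of \cite{EB}. We need its linear dependence on $X$.

\begin{Lemma}\label{blend}
Suppose that Cap holds, and that PI holds with constant $X\geq1$ at radii up to $CR_n$. Let $Q$ be an $n$-cube and let $f\in\F_{loc}$ be continuous. There is a continuous $g\in\F_{loc}$ with $g=f_Q$ on $Q$, $g=f$ outside $3Q$, and
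\[
\Gamma(g)(\overline{3Q})\leq CX\,\Gamma(f)(Q^*),
\]
where $C$ does not depend on $X$.
\end{Lemma}

\begin{proof}
Let $\Omega$ be the interior of $3Q$. Take a Whitney cover of $\Omega$ by balls $B_j=B(x_j,r_j)$ with $r_j=\dist(x_j,\partial\Omega)/(100\Lambda)$, such that the balls $10\Lambda B_j$ have bounded overlap. By Cap there is a partition of unity $\theta_j$ on $\Omega$, supported in the $2B_j$, with $\cE(\theta_j)\leq C\mu(B_j)/\Psi(r_j)$.

Put $c_j=f_Q$ if $2B_j$ meets $Q$, and $c_j=f_{B_j}$ otherwise. Let $g=\sum c_j\theta_j$ in $\Omega$ and $g=f$ elsewhere. This function is continuous because $f$ is. On $B_j$ we have $g-c_j=\sum_k(c_k-c_j)\theta_k$, so
\[
\Gamma(g)(B_j)\leq C\,\frac{\mu(B_j)}{\Psi(r_j)}\max\big\{|c_k-c_j|^2:\ 2B_k\cap B_j\neq\emptyset\big\}.
\]
If only the averages $f_{B_k}$ occur on the right, PI bounds it by $CX\Gamma(f)(10\Lambda B_j)$. The value $f_Q$ occurs for a bounded number of indices $j$, all with $r_j\asymp R_n$. For these, PI gives the bound $CX\Gamma(f)(Q^*)$. Sum over $j$ and apply Lemma \ref{glue}.
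\end{proof}

\begin{Lemma}\label{cut}
Suppose that $|F^n-x|\leq XR_n$. Below, $C$ may depend on $X$, while $C_d$ depends only on $d$. Every ball $B$ of radius $r\geq CR_n$ has a cutoff $\eta$, supported in $\frac{11}{10}B$, such that
\begin{equation}\label{cap}
\Gamma_n(\eta)(\R^d)\leq C_d\,a_nr^{-2}\mu_n(B).
\end{equation}
If PI and Cap also hold with constant $X$, then for every $n$-cube $Q$,
\begin{equation}\label{trace}
\int_Q|f-f_Q|^2d\Gamma_n(F^n)\leq CR_n^2\,\Gamma_n(f)(Q^*),
\end{equation}
and
\begin{equation}\label{cs}
\int f^2d\Gamma_n(\eta)\leq C_d\frac{a_n}{r^2}\int_{2B}f^2d\mu_n+C\frac{R_n^2}{r^2}\,\Gamma_n(f)(2B).
\end{equation}
In particular, if $|F^n-x|\leq XR_n$ for all $n$, then Cap holds, and PI implies CS.
\end{Lemma}

\begin{proof}
Let $\eta=\varphi(F^n)$, where $\varphi$ is smooth, $0\leq\varphi\leq1$, $\varphi=1$ on $1.02B$, $\varphi=0$ outside $1.08B$, and $|\nabla\varphi|\leq C_d/r$. Then $\Gamma_n(\eta)\leq C_dr^{-2}1_{1.1B}\Gamma_n(F^n)$. Since $\Gamma_n(F^n)(Q)\leq da_n\mu_n(Q)$, this gives \eqref{cap}.

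Let $g$ be given by Lemma \ref{blend} and put $u=f-g$. This function is supported in $\overline{3Q}$ and equals $f-f_Q$ on $Q$. Test the equation for $F^n_i$ with $u^2(F^n_i-c)$, where $c$ is a value of $F^n_i$ on $Q$. This gives
\[
\int u^2d\Gamma_n(F^n_i)\leq4\int|F^n_i-c|^2d\Gamma_n(u)\leq CR_n^2\,\Gamma_n(f)(Q^*),
\]
which is \eqref{trace}. To get \eqref{cs}, write $f^2\leq2f_Q^2+2|f-f_Q|^2$ on each cube and sum.

For the last statement, take $n=n(r)-j$ with a fixed large $j$ and use local comparison.
\end{proof}

\subsection{Dimension two: case (a) of Theorem \ref{main}}

A star denotes quantities attached to the potential $-V$. The effective conductivities are $Z_nD_n$ and $Z_n^*D_n^*$. Planar duality \cite[Chapter 1]{JKO} (see also \cite[Proposition 4.1]{BO}) states that
\begin{equation}\label{dual}
Z_n^*D_n^*=Z_nD_n/\det(Z_nD_n).
\end{equation}
So $-V$ also satisfies \eqref{iso}, and $1\leq Z_na_n\,Z_n^*a_n^*\leq\kappa$.

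\begin{Lemma}\label{plane}
For all $n$, $\Osc(F^n-F^{n-1})\leq CR_n$. Consequently $|F^n-x|\leq CR_n$ for a suitable choice of the additive constant.
\end{Lemma}

\begin{proof}
Write $R=R_n$. Fix a unit vector $l$ and put $u=F^n_l$, $v=F^{n-1}_l$ and $g=|\nabla u|+|\nabla v|$. The functions $u$ and $v$ are $C^1$ and satisfy the maximum principle, and $u-v$ is $R\Z^2$-periodic. For an $n$-cube $Q$ we have $\int_Qg^2e^{-2V_n}dx\leq CR^2Z_na_n$.

Choose a smooth $\psi$ such that $\psi-x_1/R$ is $R\Z^2$-periodic and $\int_Q|\nabla\psi|^2e^{2V_n}dx\leq2Z_n^*a_n^*$. By Cauchy--Schwarz, $\int_Qg|\nabla\psi|\,dx\leq CR$.

On the cylinder $\R^2/R\Z e_2$, the set $\{0\leq\psi<1\}$ is a fundamental domain for the translation by $Re_1$. By the coarea formula and Sard's theorem, $\psi$ has a regular level set on which the integral of $g$ is at most $CR$. This level set separates the two ends of the cylinder, so it contains a closed curve that winds once around it. Lifting this curve, and then exchanging the coordinates, we obtain curves $\gamma_1,\gamma_2:\R\to\R^2$ with
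\[
\gamma_1(s+1)=\gamma_1(s)+Re_2,\qquad\gamma_2(t+1)=\gamma_2(t)+Re_1 .
\]
The integral of $g$ over one period of either curve is at most $CR$. The two curves must cross, say at $p=\gamma_1(0)=\gamma_2(0)$.

The map $G(s,t)=\gamma_1(s)+\gamma_2(t)-p$ stays at a bounded distance from a linear isomorphism, so it has degree $\pm1$. It sends the boundary of $[0,1]^2$ to a loop $\ell$ through $p$, made of four translated periods of the two curves. Thus $\int_\ell g\leq CR$. It sends the boundaries of the other unit squares to the translates of $\ell$ under $R\Z^2$.

By additivity of the degree, every point of the plane has a translate $x$ that lies on $\ell$ or around which $\ell$ has nonzero winding number. In the second case $x$ lies in a bounded component of $\R^2\setminus\ell$. In both cases the maximum principle gives $|u(x)-u(p)|+|v(x)-v(p)|\leq CR$. Since $u-v$ is periodic, the first claim follows.

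The second claim follows by summation, since $F^m=x$ for $m<0$ and $\sum_{m\leq n}R_m\leq2R_n$.
\end{proof}

For $B=B(x,r)$ and $n=n(r)$ put $c(B)=\mu(B)/\Psi(r)$, so that $c(B)\asymp e^{-2W_n(x)}Z_na_n$. By duality, $c^*(B)\asymp1/c(B)$. Apply Lemmas \ref{plane} and \ref{cut} to $V$ and to $-V$, and mollify. We obtain smooth cutoffs $\eta,\eta^*$ for $B$, supported in $\frac{11}{10}B$, with
\[
\int|\nabla\eta|^2e^{-2V}dx\leq Cc(B),\qquad\int|\nabla\eta^*|^2e^{2V}dx\leq C/c(B).
\]
For almost every $t\in(0,1)$, the set $\{\eta^*=t\}$ contains a closed curve surrounding $B$. By the coarea formula, every $C^1$ function $f$ therefore admits a closed curve $\gamma\subset\frac{11}{10}B$ surrounding $B$ on which
\begin{equation}\label{CL}
\Osc_\gamma f\leq\int|\nabla f||\nabla\eta^*|\,dx\leq C\Big(\Gamma(f)(\tfrac{11}{10}B)\big/c(B)\Big)^{1/2}.
\end{equation}

Let $u>0$ be harmonic in $2B$, and let $\eta$ be the above cutoff for the ball $\frac{11}{10}B$. Testing the equation with $\eta^2/u$ gives $\Gamma(\ln u)(\frac{11}{10}B)\leq4\cE(\eta)\leq Cc(B)$. By \eqref{CL} and the maximum principle, $\Osc_B\ln u\leq C$. This is the elliptic Harnack inequality.

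It remains to bound the capacity from below. Let $f$ be smooth, with $f=1$ on $B$ and $f=0$ outside $2B$. Apply \eqref{CL} to $B(x',2r)$, where $|x'-x|=2r$. The curve $\gamma$ meets both $B$ and the complement of $2B$, so $\cE(f)\geq c(B)/C$. Condition (iii) of Theorem \ref{known} therefore holds. \qed

\subsection{Even potentials: case (b) of Theorem \ref{main}}

A multi-scale form is \emph{even} if each $(\mu_n,\Gamma_n)$ is invariant under the reflections $x_i\mapsto-x_i$. It is then invariant under reflection in every face of an $n$-cube. Case (b) follows from Theorem \ref{known} and the next proposition.

\begin{Proposition}\label{even}
Let an even multi-scale form satisfy \eqref{iso} for all $n\in\Z$. Suppose that, for each $R$, PI holds with some finite constant at all radii up to $R$. Then PI and CS hold with constants depending only on $d,\alpha,K,\kappa,\rho_{\max}$.
\end{Proposition}

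\begin{proof}
\emph{Step 1: the harmonic coordinates.} By uniqueness, $F^n_i$ can be chosen odd in $x_i$. It then equals $mR_n$ on the hyperplane $x_i=mR_n$, for every $m\in\Z$. On each slab $mR_n\leq x_i\leq(m+1)R_n$, truncate it to the interval $[mR_n,(m+1)R_n]$. By Lemma \ref{glue}, the result is a competitor with no larger energy, so it equals $F^n_i$. Thus $|F^n_i-x_i|\leq R_n$.

By Lemma \ref{cut}, Cap holds and it is enough to prove PI. Take $\Lambda=12\sqrt d\,\rho_{\max}$ and fix $R$. Let $X<\infty$ be the least constant $X\geq1$ for which PI holds at radii up to $R$. Constants denoted $C$ will not depend on $X$ or $R$.

\emph{Step 2: an estimate along rows.} Let $CR_n\leq R$, let $f\in\F_{loc}$ be continuous, and put $e(Q)=\Gamma(f)(Q^*)/\mu(Q)$ for $n$-cubes $Q$. Let $Q'=Q+LR_ne_i$ with $L\geq1$. We claim that
\begin{equation}\label{row}
|f_Q-f_{Q'}|\leq C\Psi(R_n)^{1/2}\Big(X^{1/2}\big(e(Q)+e(Q')\big)^{1/2}+\sum_Se(S)^{1/2}\Big),
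\end{equation}
where $S$ runs over the $L+1$ cubes of the row from $Q$ to $Q'$. The point is that $X$ multiplies only the two end terms.

For $L\leq3$ this follows from PI. Let $L\geq4$ and, to fix notation, $i=1$. Apply Lemma \ref{blend} at $Q$ and at $Q'$. We obtain a function $g$ equal to $f_Q$ on $Q$, to $f_{Q'}$ on $Q'$, and to $f$ outside $3Q\cup3Q'$.

Extend $g$ from the row by repeated reflection in its lateral faces. Then extend it in the first direction by
\[
\tilde g(x+(L+1)R_ne_1)=\tilde g(x)+b,\qquad b=f_{Q'}-f_Q .
\]
Lemma \ref{glue}, applied to one family of parallel faces at a time, shows that $\tilde g\in\F_{loc}$ and that its $\Gamma_n$-energy on each mirror image of a cube $\overline S$ is that of $g$ on $\overline S$. Nothing is added at the junctions in the first direction, where $\tilde g$ is locally constant.

The function $\tilde g-bF^n_1/((L+1)R_n)$ is periodic, with a period cell $P$ made of $2^{d-1}$ mirror images of the row. Since $F^n_1$ is harmonic,
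\[
\Gamma_n(\tilde g,F^n_1)(P)=\frac{b}{(L+1)R_n}\Gamma_n(F^n_1)(P)=2^{d-1}\frac b{R_n}(D_n)_{11}\,\mu_n(Q).
\]
Apply Cauchy--Schwarz on each cube of $P$. This gives
\[
|b|\leq\frac{R_n}{(D_n)_{11}^{1/2}}\sum_S\Big(\frac{\Gamma_n(g)(\overline S)}{\mu_n(S)}\Big)^{1/2}.
\]
By \eqref{iso}, $R_n^2/(D_n)_{11}\leq C\Psi(R_n)$. Only a bounded number of the cubes $\overline S$ meet $\overline{3Q}\cup\overline{3Q'}$. So Lemma \ref{blend} and local comparison give \eqref{row}.

\emph{Step 3: exchanging digits.} Let $N=n+k$, with $k$ large. Let $Q_N$ be an $N$-cube, and let $m$ be the normalized restriction of $\mu$ to $Q_N$. Take independent points $\xi,\xi'$ with law $m$. Write $\lfloor x\rfloor_j$ for the corner of the $j$-cube containing $x$, and put
\[
\xi_j=\lfloor\xi'\rfloor_j+\xi-\lfloor\xi\rfloor_j,\qquad n\leq j\leq N .
\]
Then $\xi_N=\xi$, and $\xi_n$ lies in the same $n$-cube as $\xi'$.

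The law of $\xi_j$ gives each $j$-cube the same mass as $m$ does. By local comparison, the conditional law of $\xi_j$ in such a cube is comparable to normalized $\mu_j$, and so is that of $m$. Hence the law of $\xi_j$ is at most $Cm$.

The points $\xi_j$ and $\xi_{j-1}$ lie in one $j$-cube and differ by a vector of $R_{j-1}\Z^d$. Pass from one to the other by changing one coordinate at a time. Each intermediate point is obtained from $\xi_j$ by one of a bounded number of translations, and each of these changes $\mu$ by a bounded factor. So the law of each intermediate point is also at most $Cm$. We have joined $\xi$ to $\xi_n$ by $dk$ steps, each along a row of $n$-cubes.

Let $\bar f$ equal $f_Q$ on each $n$-cube $Q$, and put $E=\Gamma(f)(3Q_N)/\mu(Q_N)$. The mean of $e(Q)$ under $m$ is at most $CE$, and $e(S)\leq C_kE$ for every $n$-cube $S\subset Q_N$. Apply \eqref{row} to each step and use the triangle inequality in $L^2$. We get
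\[
\E|\bar f(\xi)-\bar f(\xi')|^2\leq(Ck^2X+C_k)\Psi(R_n)E .
\]
By PI, $\int|f-\bar f|^2dm\leq CX\Psi(R_n)E$. By \eqref{scale}, $\Psi(R_n)\leq C4^{-k}\Psi(R_N)$. Hence
\begin{equation}\label{cube}
\inf_c\int_{Q_N}|f-c|^2d\mu\leq(Ck^24^{-k}X+C_k)\,\Psi(R_N)\,\Gamma(f)(3Q_N).
\end{equation}

\emph{Step 4: absorption.} Let $B=B(x,r)$ with $r\leq R$, and let $N$ be minimal with $R_N\geq4r$. For $k$ large, $n=N-k$ satisfies $CR_n\leq R$. There is $v\in R_{n(r)}\Z^d$, with $|v|\leq Cr$, such that $B+v$ lies in an $N$-cube $Q_N$. Then $3Q_N-v\subset\Lambda B$.

Translation by $v$ changes $\mu$ and $\Gamma$ by bounded factors, so \eqref{cube} yields PI on $B$. Therefore $X\leq Ck^24^{-k}X+C_k$. Fix $k$ so that $Ck^24^{-k}\leq1/2$. Then $X\leq2C_k$, whatever the value of $R$.
\end{proof}

\subsection{Large ratios: case (c) of Theorem \ref{main}, and Theorem \ref{open}}

For positive definite matrices, let
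\[
\h(A,A')=\ln\big(\lambda_{\max}(A^{-1}A')/\lambda_{\min}(A^{-1}A')\big)
\]
be Hilbert's projective distance. For comparable forms with the same domain, let $\h(\cE,\cE')$ be the logarithm of $\sup(\cE'/\cE)/\inf(\cE'/\cE)$.

\subsubsection{Homogenization uniformly in the number of scales}

\begin{Lemma}\label{homog}
Let a multi-scale form satisfy PI (with $\Lambda=2$) and CS with constant $X$, and let \eqref{iso} hold for a given $n$. Suppose that $\rho_{\min}$ is large in terms of $d,\alpha,K,\kappa,X$. Then the following hold, with $\varepsilon=C\rho_{\min}^{-\alpha/2}$ and $C$ depending on the same quantities.
\begin{enumerate}
\item[(i)] $|F^n-x|\leq CR_n$.
\item[(ii)] At all radii $r\geq R_{n+1}$, the pair $(\mu_n,\Gamma_n)$ satisfies PI and CS with $r^2/a_n$ in place of $\Psi(r)$ and with the constant $C_d\kappa$, which does not depend on $X$.
\item[(iii)] $(1-\varepsilon)H_{U_{n+1}}(D_n)\leq D_{n+1}\leq(1+\varepsilon)H_{U_{n+1}}(D_n)$.
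\item[(iv)] Let two comparable forms $\cE,\cE'$, with the same $\mu$ and the same potentials, satisfy the hypotheses for all $n$. Then $\h(\cE,\cE')\leq\varepsilon+\sup_n\h(D_n,D_n')$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $R,D,a,F$ for $R_n,D_n,a_n,F^n$. The constant in $\varepsilon$ may change from line to line.

(i) On $B(0,R_{n+1})$, the form $\Gamma_n$ coincides with a bounded perturbation of $\Gamma$. By Theorem \ref{known}, this perturbation satisfies the elliptic Harnack inequality. So there is a constant $L$ such that, if $\rho_{\min}\geq L$, then for $Q=[0,R)^d$,
\[
\Osc_QF_i\leq\tfrac12\Osc_{B(0,LR)}F_i\leq\tfrac12\Osc_QF_i+CLR .
\]
The second inequality uses the periodicity of $F-x$. This proves (i). In particular \eqref{trace} and \eqref{cs} hold.

We next prove two estimates from which the rest will follow. Divide $\mu_n$ and $\Gamma_n$ by $Z_n$, so that $\mu_n(Q)=|Q|$. Let $s=(R_nR_{n+1})^{1/2}$. Then $R/s\leq\varepsilon$, and both $W_n$ and $U_{n+1}(\cdot/R_{n+1})$ vary by at most $\varepsilon$ over distances $3s$.

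Let $\phi$ be a smooth probability density supported in $B(0,s)$, with $|\nabla^j\phi|\leq Cs^{-d-j}$ for $j\leq2$. For continuous $f\in\F_{loc}$, let $\bar f$ equal $f_Q$ on each $n$-cube, and put
\[
f^\sharp=\phi*\bar f,\qquad e(x)=s^{-d}\,\Gamma_n(f)(B(x,3s)).
\]
PI at scale $R$ and the discrete Poincar\'e inequality on $\Z^d$ give a constant $c_x$ such that
\begin{equation}\label{crude}
s^{-d}\int_{B(x,2s)}|\bar f-c_x|^2dy\leq C\,\frac{s^2e(x)}a .
\end{equation}
Consequently $|\nabla f^\sharp|^2+s^2|\nabla^2f^\sharp|^2\leq Ce(x)/a$ on $B(x,s)$.

Test the equation for $F_l$ with $(f-c_x)\phi(x-F)$. This gives
\[
\int\phi(x-F)\,d\Gamma_n(f,F_l)=\sum_j\int(f-c_x)\,(\partial_j\phi)(x-F)\,d\Gamma_n(F_j,F_l).
\]
On the right, first replace $f$ by $\bar f$, using \eqref{trace}. Then replace $(\partial_j\phi)(x-F)$ on each cube by the Lebesgue average of $(\partial_j\phi)(x-\cdot)$ on that cube, using (i) and \eqref{crude}. Each replacement costs at most $C(R/s)(ae(x))^{1/2}|l|$. What remains is $Dl\cdot\nabla f^\sharp(x)$.

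On the left use Cauchy--Schwarz, together with
\[
\int\phi(x-F)\,d\Gamma_n(F_l)\leq(1+\varepsilon)\,l\cdot Dl
\]
and $|\phi(x-F(y))-\phi(x-y)|\leq\varepsilon s^{-d}$. Choosing $l=\nabla f^\sharp(x)$ and using \eqref{iso}, we obtain the first estimate:
\begin{equation}\label{low}
\nabla f^\sharp(x)\cdot D\nabla f^\sharp(x)\leq\int\phi(x-y)\,d\Gamma_n(f)(y)+\varepsilon e(x).
\end{equation}
The second estimate follows from the chain rule and (i). For smooth $g$ and every $n$-cube $Q$,
\begin{equation}\label{up}
\Gamma_n(g\circ F)(Q)\leq\int_Q\nabla g\cdot D\nabla g\,dy+CaR|Q|\sup_{Q^*}|\nabla g||\nabla^2g| .
\end{equation}

(ii) CS follows from \eqref{cs}. For PI on a ball $B$ of radius $r\geq R_{n+1}$, the norms of $f-\bar f$ in $L^2(B,\mu_n)$ and of $\bar f-f^\sharp$ in $L^2(\frac32B,dx)$ have squares at most $Cs^2a^{-1}\Gamma_n(f)(2B)$. This uses PI at scale $R$ and \eqref{crude}. By \eqref{low} and the Euclidean Poincar\'e inequality,
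\[
\inf_c\int_{\frac32B}|f^\sharp-c|^2dx\leq C_d\,\kappa\,r^2a^{-1}\,\Gamma_n(f)(2B).
\]
Since $\bar f$ is constant on cubes and $Cs^2\leq r^2$, PI follows.

(iii) Let $w=\exp(-2U_{n+1}(\cdot/R_{n+1}))$. The $\mu_{n+1}$-measure of an $(n+1)$-cube equals the integral of $w$ over it, up to a factor $1\pm\varepsilon$.

For the lower bound, take $f=F^{n+1}_l$. Then $f^\sharp-l\cdot x$ is $R_{n+1}\Z^d$-periodic, and we integrate \eqref{low} against $w\,dx$ over one period.

For the upper bound, let $g_0$ be the minimizer for $l\cdot H_{U_{n+1}}(D)l$, rescaled to period $R_{n+1}$. Use $g\circ F$, with $g=\phi*g_0$, as a test function for $D_{n+1}$. In \eqref{up}, Jensen's inequality bounds the main term. The error term is controlled by
\[
\sup_{Q^*}\big(|\nabla g|^2+s^2|\nabla^2g|^2\big)\leq Cs^{-d}\int_{B(x,2s)}|\nabla g_0|^2dy,\qquad x\in Q .
\]

(iv) Let $f\in\F\cap C_c$. The function $f^\sharp$ is the same for the two forms. Restore the factor $Z_n$ and put
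\[
J_n(A)=Z_n\int\nabla f^\sharp\cdot A\nabla f^\sharp\,e^{-2W_n}dx .
\]
Let $F'$ be the harmonic coordinates of $\cE'$ at level $n$. By \eqref{low} for $\cE$ and \eqref{up} for $\cE'$,
\[
J_n(D_n)\leq(1+\varepsilon)\cE(f),\qquad\cE'(f^\sharp\circ F')\leq(1+\varepsilon)J_n(D_n')+\varepsilon\cE'(f).
\]
As $n\to-\infty$, $f^\sharp\circ F'\to f$ uniformly, with bounded supports. By lower semicontinuity,
\[
\cE'(f)\leq(1+\varepsilon)\liminf_{n\to-\infty}\lambda_{\max}(D_n^{-1}D_n')\,\cE(f).
\]
Exchange the two forms and multiply the two bounds.
\end{proof}

\subsubsection{Proof of case (c) and of Corollary \ref{cor}}

We prove conclusion (ii) of Lemma \ref{homog} for all $n$, by induction. It holds for $n<0$, where $\mu_n$ is Lebesgue measure. Suppose that it holds at all levels below $n$.

Given $r$, put $m=\min(n(r),n)$. On any ball of radius $2r$, the pair $(\mu_n,\Gamma_n)$ is comparable to a multiple of $(\mu_{m-1},\Gamma_{m-1})$. Since $r\geq R_m$, the induction hypothesis applies to the latter at radius $r$. So $(\mu_n,\Gamma_n)$ satisfies PI and CS at all radii, with a constant $X_0$ that depends only on $d,\alpha,K,\kappa$. Choose $\rho_0$ so that Lemma \ref{homog} applies with $X=X_0$. This closes the induction.

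The same comparison gives PI and CS for $(\mu,\Gamma)$. Theorem \ref{known} completes the proof of Theorem \ref{main}. \qed

\medskip
The Harnack inequalities and the exit time estimate in Corollary \ref{cor} follow from Theorem \ref{known} and \eqref{scale}. Condition 3.1 of \cite{BO} asks that the mean exit times from a ball $B$ for $V$ and for $V_n$ agree up to a factor $C\exp(C\Osc_BW_n)$. It is enough to check this at the center of $B$.

Each $V_n$ satisfies the same hypotheses as $V$. So, if $B$ has radius $r$, the ratio of the two exit times is comparable to $a_{\min(n,n(r))}/a_{n(r)}$. Let $m=n(r)-j$, with $j$ fixed so that $B$ contains an $m$-cube. If $n\geq m$, the ratio is bounded above and below. If $n<m$, then
\[
|\ln(a_n/a_m)|\leq2\Osc(V_m-V_n)\leq2\Osc_BW_n+C . \qed
\]

\subsubsection{Proof of Theorem \ref{open}}

Write $H=H_{U_*}$. This map is monotone and homogeneous. Let $A$ not be proportional to $A_*$, and normalize it so that $A_*\leq A\leq e^{\h(A,A_*)}A_*$. The same inequalities then hold between $H(A)$ and $H(A_*)$.

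Suppose that $l\cdot H(A)l=l\cdot H(A_*)l$ for some $l\neq0$. Then the minimizer for $A$ is also the minimizer $F_l$ for $A_*$, and $(A-A_*)\nabla F_l\equiv0$. This contradicts stability. Hence $\h(H(A),A_*)<\h(A,A_*)$.

Put $M=\h(I,A_*)+2$ and $\kappa=e^M\lambda_{\max}(A_*)/\lambda_{\min}(A_*)$. By compactness there is $\gamma\in(0,\frac1{20})$ such that
\[
\h(H(A),A_*)\leq\max\{\h(A,A_*)-2\gamma,\tfrac1{20}\}\qquad\text{whenever }\h(A,A_*)\leq M .
\]
Also $\h(H_{U_k}(A),H(A))\leq8\delta$. Write $h_n=\h(D_n,A_*)$. For small $\delta$ and large $\rho_{\min}$, Lemma \ref{homog}(iii) gives
\begin{equation}\label{contract}
h_{n+1}\leq\max\{h_n-\gamma,\tfrac1{10}\},
\end{equation}
provided that $h_n\leq M$ and that the lemma applies.

For $n<0$ we have $h_n=M-2$. Suppose that $h_m\leq M$ for all $m\leq n$. Then case (c) applies to the potential $V_n$. Since $V_{n+1}-V_n$ is bounded, $V_{n+1}$ satisfies PI and CS with a constant depending only on $d,\alpha,K,\kappa$. So \eqref{contract} holds. By induction, $h_n\leq M$ for all $n$, and $h_n\leq\frac1{10}$ for large $n$. Case (c) now gives $\HK(\Psi)$. \qed

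\subsection{The self-similar case: Theorem \ref{limit}}

Let $T(x)=\rho x$ on $\T^d$. We use the following facts from the Ruelle--Perron--Frobenius theorem \cite{Bo,Ru}. The measures $\nu_n$ converge. The equilibrium state $\bar\nu$ of $-2U$ is $T$-invariant and mixing, and it has a positive continuous density with respect to $\nu$. It is Lebesgue measure if and only if $U$ is a coboundary plus a constant; the constant vanishes here because $U(0)=0$. Otherwise $\bar\nu$ is singular.

\subsubsection{The walk dimension}

Apply \eqref{discD} with $N=n+k$ and $n\geq0$. For $Q=\rho^n(z+[0,1)^d)$, the mass $\mu_N(Q)$ is comparable to a constant times $\exp(-2\sum_{i=1}^kU(z/\rho^i))$, and this weight does not depend on $n$. So $a_{n+k}\asymp a_nc_k$ for some sequence $c_k$. Taking $n=0$ gives $c_k\asymp a_k$. Thus $a_{n+k}\asymp a_na_k$, and Fekete's lemma gives $a_n\asymp\lambda^n$. We have $\lambda\leq1$ because $a_n\leq1$.

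Suppose that $\lambda=1$, so that $D_n\geq cI$. Fix $e\in\R^d$, put $l=D_n^{-1}e$, and consider on $\T^d$ the vector measures $(\nabla F^n_l)(\rho^nx)\,\nu_n(dx)$. They are divergence free and have total mass $e$. Their densities have squared norm $e\cdot D_n^{-1}e\leq C$ in $L^2(\nu_n)$. So a subsequence converges weakly to a divergence-free measure $v\nu$, with $v\in L^2(\nu)$ and $\int v\,d\nu=e$.

For smooth $\varphi$, test this measure with $\varphi\circ T^m$ and let $m\to\infty$. By mixing,
\[
0=\int(\nabla\varphi\circ T^m)\cdot v\,d\nu\longrightarrow e\cdot\int\nabla\varphi\,d\bar\nu .
\]
Since $e$ and $\varphi$ are arbitrary, $\bar\nu$ is Lebesgue measure, and $U$ is a coboundary. This proves part 1.

\subsubsection{Subsequential limits}

In case (A) the matrices $D_n$ are scalar, and Theorem \ref{main}(b) applies. In case (B), Theorem \ref{open} applies, and the constants in $\HK(\Psi)$ and in $a_n\asymp\lambda^n$ do not depend on $\rho$.

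From now on $W_j=\sum_{k>j}U(\cdot/\rho^k)$ for all $j\in\Z$. Put
\[
\mu^{(n)}=e^{-2W_0}\nu_n,\qquad\Gamma^{(n)}(f)=a_n^{-1}|\nabla f|^2\mu^{(n)} .
\]
Then $Y^n$ has Dirichlet form $\frac12\cE^{(n)}$, and $\mu^{(n)}\to\mu^\infty$ vaguely. For $n\geq-j$, the form $\Gamma^{(n)}_j=e^{2W_j}\Gamma^{(n)}$ is $\rho^j\Z^d$-periodic, with effective diffusivity $D_{n+j}/a_n$.

The $Y^n$ satisfy \eqref{HK} uniformly in $n$, with scale functions comparable to $r^{d_w}$ for $r\geq\rho^{-n}$. So their laws are tight, and their heat kernels are locally equicontinuous for $t>0$. Every subsequence therefore has a further subsequence along which the kernels converge locally uniformly.

The limit is a symmetric conservative Feller kernel satisfying $\HK(r^{d_w})$. Along this subsequence, $Y^n$ converges in law, from every point, to the associated diffusion. Its Dirichlet form $\frac12\cE$ on $L^2(\mu^\infty)$ is regular and strongly local. By \eqref{besov}, any two such limit forms have the same domain $\F$ and are comparable.

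\begin{Lemma}\label{limform}
Each limit $\cE$ is a multi-scale form with $U_k=U$ and $R_k=\rho^k$ for all $k\in\Z$. Its effective diffusivity at level $j$ is $\lim D_{n+j}/a_n$, the limit being taken along the subsequence. In case (A), $\cE$ is invariant under signed permutations.
\end{Lemma}

\begin{proof}
Call a sequence $(u_n)$ \emph{admissible} if the $u_n$ are continuous, have a common compact support, have bounded energies $\cE^{(n)}(u_n)$, and converge uniformly to some $u$. Let $P^{(n)}_t$ be the semigroup of $Y^n$. Since $\cE^{(n)}(u_n)\geq2t^{-1}\langle u_n-P^{(n)}_tu_n,u_n\rangle$ for every $t$, we then have $u\in\F$ and $\cE(u)\leq\liminf\cE^{(n)}(u_n)$.

For $\psi\in C_c$, let $f_n=\int_0^\infty e^{-t}P^{(n)}_t\psi\,dt$. These functions decay exponentially, uniformly in $n$, and converge uniformly to the corresponding resolvent $f$ of the limit. They satisfy $\cE^{(n)}(f_n,\cdot)=\langle\dot f_n,\cdot\rangle$ with $\dot f_n=2(\psi-f_n)$. For three such sequences $f_n,g_n,h_n$ and an admissible $u_n$, the Leibniz rule gives
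\begin{align*}
2\int h_n\,d\Gamma^{(n)}(f_n,g_n)&=\int\big(\dot f_ng_nh_n+f_n\dot g_nh_n-f_ng_n\dot h_n\big)\,d\mu^{(n)},\\
\int h_n\,d\Gamma^{(n)}(f_n,u_n)&=\int\dot f_nh_nu_n\,d\mu^{(n)}-\int u_n\,d\Gamma^{(n)}(f_n,h_n).
\end{align*}
The same identities hold for the limit form, and the limits $h$ are dense in $C_0(\R^d)$. So the first identity shows that $\Gamma^{(n)}(f_n,g_n)\to\Gamma(f,g)$ vaguely. The second then shows that $\Gamma^{(n)}(f_n,u_n)\to\Gamma(f,u)$.

Let $\C$ be the algebra generated by the functions $\varphi(f)$, where $f$ is a resolvent as above and $\varphi$ is smooth and vanishes near $0$. It is a core of $\cE$, and it contains functions equal to $1$ on any given ball. Each $v\in\C$ is the limit of an admissible sequence $v_n$, given by the same expression in the $f_n$. By the chain rule,
\begin{equation}\label{rec}
\Gamma^{(n)}(v_n,u_n)\to\Gamma(v,u)\qquad\text{for every admissible }(u_n).
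\end{equation}
Multiplying by cutoffs from $\C$, we see that \eqref{rec} also holds when $u_n\to u$ locally uniformly with locally bounded energies.

Let $\sigma$ be a translation by a vector of $\rho^j\Z^d$ or, in case (A), a signed permutation. It changes $\Gamma^{(n)}$ by a factor that is bounded uniformly in $n$. So $v_n\circ\sigma$ is admissible, and $\cE(v\circ\sigma)\leq C\cE(v)$. For $u,v\in\C$, the measure $\Gamma^{(n)}_j(v_n,u_n\circ\sigma^{-1})$ is the image under $\sigma$ of $\Gamma^{(n)}_j(v_n\circ\sigma,u_n)$. We can apply \eqref{rec} to both measures. So the same identity holds for $\Gamma_j$, first on $\C$ and then, by density, on $\F$. This is the required invariance.

Finally, let $G_n=\rho^{-n}F^{n+j}(\rho^n\cdot)$ be the harmonic coordinates of $\Gamma^{(n)}_j$. The functions $G_n-x$ are uniformly bounded, by Step 1 of Proposition \ref{even} or by Lemma \ref{homog}(i). They are equicontinuous by the Harnack inequality, and the $G_n$ have locally bounded energies. So a subsequence converges uniformly to some $G$.

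By \eqref{rec}, $G$ is harmonic for $\Gamma_j$, so it gives the harmonic coordinates of $\Gamma_j$. For components $p,q$ and $v\in\C$,
\[
\int v_n\,d\Gamma^{(n)}_j(G_{n,p},G_{n,q})=-\int G_{n,p}\,d\Gamma^{(n)}_j(v_n,G_{n,q}).
\]
By \eqref{rec} and the same identity for $G$, this converges to $\int v\,d\Gamma_j(G_p,G_q)$. These measures are periodic, so their masses per period converge. This is the convergence of the effective diffusivities.
\end{proof}

\subsubsection{Uniqueness of the limit}

Let $\cE$ and $\cE'$ be two limit forms, and suppose that they are not proportional. Following \cite{BBKT}, we amplify their difference. Put $m=\inf\cE'/\cE$. Given $L>1$, choose $t>0$ so that
\[
\cE''=\cE+t(\cE'-m\cE)\qquad\text{satisfies}\qquad\inf\cE''/\cE=1,\quad\sup\cE''/\cE=L .
\]

Inequalities between strongly local forms pass to their energy measures. This is Le Jan's domination principle, and it follows by letting $\theta\to\infty$ in
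\[
\cE(g\cos\theta f)+\cE(g\sin\theta f)=\cE(g)+\theta^2\int g^2d\Gamma(f),\qquad f,g\in\F\cap C_c .
\]
So $\Gamma''=\Gamma+t(\Gamma'-m\Gamma)$ satisfies $\Gamma\leq\Gamma''\leq L\Gamma$. It also obeys the chain rule. Hence $\cE''$ is a strongly local regular Dirichlet form with energy measure $\Gamma''$. By Lemma \ref{limform} and linearity, it is a multi-scale form.

\emph{Case (A).} The forms $\cE$ and $\cE''$ are even, their effective diffusivities are scalar, and they satisfy PI with finite constants. By Proposition \ref{even}, they satisfy PI and CS for their own scale functions $\Psi$ and $\Psi''$, with constants that do not depend on $L$. Then \eqref{besov} gives
\[
\cE''\leq C\liminf_{j\to-\infty}\frac{\Psi(\rho^j)}{\Psi''(\rho^j)}\;\cE,\qquad\cE\leq C\liminf_{j\to-\infty}\frac{\Psi''(\rho^j)}{\Psi(\rho^j)}\;\cE'' .
\]
The product of the two lower limits is at most $1$, so $L\leq C^2$. This is false for large $L$.

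\emph{Case (B).} Take $L=e$. Then $\cE$ and $\cE''$ satisfy PI and CS with a constant independent of $\rho$. So Lemma \ref{homog} and \eqref{contract} apply to both, once $\rho_1$ is large enough.

Write $D_j(\cE)$ and $D_j(\cE'')$ for their effective diffusivities. By Lemma \ref{limform} and the proof of Theorem \ref{open}, $\h(D_j(\cE),A_*)\leq\frac1{10}$ for all $j\in\Z$. Hence $\h(D_j(\cE''),A_*)\leq\frac{11}{10}\leq M$ for all $j$. Iterating \eqref{contract} from $j=-\infty$ improves this to $\h(D_j(\cE''),A_*)\leq\frac1{10}$. Lemma \ref{homog}(iv) now gives
\[
1=\h(\cE,\cE'')\leq\varepsilon+\tfrac15,
\]
which is false for large $\rho$.

\medskip
In both cases $\cE'$ is a multiple of $\cE$. By Lemma \ref{limform}, the effective diffusivity of either form at level $0$ has largest eigenvalue $1$. So $\cE'=\cE$, and the whole sequence $Y^n$ converges.

Lemma \ref{limform} with $j=1$ now shows that $a_{n+1}/a_n$ converges. The limit is $\lambda$, because $a_n\asymp\lambda^n$. Passing to the limit in the identity
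\[
Y^{n+1}_t=\rho^{-1}Y^n_{\rho^2a_nt/a_{n+1}}
\]
gives the scale invariance of $Y$. This completes the proof of Theorem \ref{limit}. \qed

\end{document}
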